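\documentclass[reqno,10pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cat}{\mathscr{C}}
\newcommand{\fuse}{\boxtimes}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[]{Ghosts in general --- The standard module Verlinde formula for vertex algebras of ghost type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The standard module formalism predicts the fusion rules of logarithmic, non-$C_2$-cofinite vertex algebras from the modular transformations of their characters. We prove this prediction for a class of vertex algebras defined by two properties of the bosonic ghosts, one concerning the associated variety and one concerning the conformal weight $0$ space. Every such algebra is shown to have an inverse Hamiltonian reduction, that is, an embedding into a half lattice algebra tensored with a $C_2$-cofinite algebra $W$. If $W$ is strongly rational, then fusion of weight modules exists, is exact and satisfies the standard Verlinde formula. No tensor structure is assumed and no fusion product is computed by hand. The result covers the bosonic ghosts of every rank, affine $\mathfrak{sl}_2$ at every non-integral admissible level, the $\mathcal{B}_p$ algebras, and the subregular W-algebras of types A and B at every nondegenerate admissible level.
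\end{abstract}

\maketitle

\section{Introduction}

A vertex operator algebra is called strongly rational if it is simple, self-dual, of CFT type, rational and $C_2$-cofinite. Huang \cite{HuaVer} proved that the fusion rules of such an algebra are given by the Verlinde formula. Ghost systems and affine vertex algebras at fractional level lie far outside this theorem, since they have continuous families of simple modules whose conformal weights need not be bounded below. The standard module formalism of Creutzig and Ridout \cite{CR,RW} is the conjectured replacement. One finds a continuous family of standard modules whose characters close under the modular group, expands all other modules in this family, and inserts the resulting $S$-kernels into an integral version of the Verlinde formula. The conjecture is that the outcome is the class of the fusion product.

This conjecture has mostly been confirmed one algebra at a time. Allen and Wood \cite{AW} did so for the rank $1$ bosonic ghosts by determining every fusion product and comparing with the prediction, and they posed the problem of finding a conceptual proof. For affine $\mathfrak{sl}_2$ at admissible level, the tensor structure, rigidity and fusion rules were obtained in \cite{CreTen,CMY,NORW}; see also \cite{CL}. The closest work to ours is that of Creutzig \cite{CreVer}, who derives the Verlinde formula from assumptions on the module category. These include a rigid tensor structure and a free field realisation whose simple modules in that category are all local. He applies his result to the singlet algebras and to $\mathfrak{sl}_2$. There has also been recent general progress on rigidity \cite{McR} and on modular invariance for quasi-lisse algebras \cite{AvEL}.

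Here we prove the conjecture from conditions on the vertex algebra itself. We say that $V$ is of \emph{ghost type} if, roughly, its associated variety reduces to a point under a torus of currents and, for some choice of conformal vector, its weight $0$ space is the coordinate ring of a toric variety (Definition \ref{def:ghost}). Write $\chi(M)$ for the expansion of a module $M$ in standard modules.

\begin{thm*}
Let $V$ be of ghost type. Then $V$ embeds conformally into $\Pi\otimes W$, where $\Pi$ is a half lattice algebra and $W$ is simple, $C_2$-cofinite and of CFT type. Suppose that $W$ is self-dual.
\begin{enumerate}
\item Finitely generated weight modules are closed under fusion, fusion is exact, and
\[
\chi(M\fuse N)\,\chi(V)=\chi(M)\,\chi(N)
\]
in the completed fusion ring of $\Pi\otimes W$.
\item If $W$ is also rational, then almost every standard module is simple and projective, and the standard Verlinde formula holds for all $M$ and $N$ with real charges.
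\end{enumerate}
\end{thm*}

Rationality of $W$ is equivalent to the semisimplicity of typical blocks, which is one of the premises of the formalism (Proposition \ref{prop:typical}). The theorem applies in particular to the Bershadsky--Polyakov minimal models at nondegenerate levels, whose fusion rules were predicted in \cite{FR}. It does not apply to most admissible affine vertex algebras of higher rank, whose associated varieties are too large, and we do not treat superalgebras.

We take from \cite{CLR,CreVer} the idea of inducing modules to the free field algebra, and from \cite{CreTen} the idea of obtaining a tensor structure by way of an auxiliary algebra whose modules are lower bounded. The main new tool is a valuation on weight modules, given by the order of vanishing of a weight $0$ field. It is superadditive under fusion. This forces all simple modules over the free field algebra to be local, and then forces induction to be exact.

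In Section \ref{sec:alg} we define algebras of ghost type, construct their free field realisations and give examples. Section \ref{sec:std} classifies simple weight modules and defines $\chi$. Section \ref{sec:tensor} shows that fusion exists and is exact, and Section \ref{sec:ver} proves the Verlinde formula. Two finiteness estimates are deferred to Appendix \ref{sec:app}.

\section{Vertex algebras of ghost type}\label{sec:alg}

In this section we introduce the algebras to be studied and show that inverting one field turns them into free field algebras.

\subsection{The algebras}

Let $V$ be a simple, finitely strongly generated vertex algebra with a conformal vector $\omega^\circ$ whose weights $\Delta$ lie in $\frac12\ZZ_{\ge0}$. Assume that $V_0=\CC\mathbf 1$ and $L_1^\circ V_1=0$, so that $V$ is self-dual \cite{LiForm}. Let $\h\subset V_1$ be an abelian subalgebra of dimension $d\ge1$ whose zero modes act semisimply. Their eigenvalues are called \emph{charges}, and we assume that they generate a lattice $Q$ of rank $d$ spanning $\h^*$. We write $Q^*\subset\h$ for the dual lattice, $M^\beta$ for the charge $\beta$ subspace of $M$, and $k$ for the level, so $h_1h'=k(h,h')\mathbf 1$. Let $R_V=V/C_2(V)$.

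\begin{defn}\label{def:ghost}
The algebra $V$ is of \emph{ghost type} if the following hold.
\begin{itemize}
\item[(G1)] $R_V$ has Krull dimension at most $2d$, and $R_V^0/\h R_V^0$ is finite dimensional.
\item[(G2)] For some $\rho\in\h$, the conformal vector $\omega=\omega^\circ+\partial\rho$ has weights in $\ZZ_{\ge0}$. Its weight $0$ space is isomorphic, as a $Q$-graded algebra, to the algebra $\CC[\Gamma]=\bigoplus_{\alpha\in\Gamma}\CC e^\alpha$ of a submonoid $\Gamma$ that generates $Q$.
\end{itemize}
\end{defn}

For the rank $1$ ghosts, $\omega^\circ$ and $\omega$ have central charges $-1$ and $2$, and $\CC[\Gamma]=\CC[\gamma]$.

From now on $V$ is of ghost type, and \emph{weight} refers to $L_0=L_0^\circ-\rho_0$. We have $\Delta(e^\alpha)=\rho(\alpha)$ and $2\rho\in Q^*$. The monoid $\Gamma$ is generated by the charges of the finitely many strong generators of weight $0$. Let $\alpha_0$ be the sum of these charges and put $e=e^{\alpha_0}$. For any field we write $a(z)=\sum_j a[j]z^j$.

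Weight $0$ fields commute with each other, and their non-negative products lower weight. Hence, if $a$ has weight $n$, every $(n+1)$-fold commutator of weight $0$ fields with $a(z)$ vanishes. In particular, the vectors on which a given $e^\alpha[j]$ acts nilpotently form a submodule of any weak module.

\subsection{Free field realisation}

We say that a weak module has \emph{order} $r$ if $e[j]$ is locally nilpotent for $j<r$ and $e[r]$ is bijective. The next lemma combines the localisation of vertex algebras of \cite{MSV} with Mathieu's interpolation argument \cite{Mat}.

\begin{lem}\label{lem:loc}\leavevmode
\begin{enumerate}
\item Let $M$ be a weak module on which $e[j]$ is locally nilpotent for $j<r$ and $s=e[r]$ is injective. Then $M[s^{-1}]$ is a weak module of order $r$ containing $M$. If the $h_n$, $h\in\h$, $n>0$, are locally nilpotent on $M$, then they are locally nilpotent on $M[s^{-1}]$.
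\item $A=V[e[0]^{-1}]$ is a conformal vertex algebra extension of $V$. Every weak $V$-module of order $r$ is an $A$-module in a unique way, and $V$-module maps between modules of order $r$ are $A$-module maps.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $p\in\ZZ$ and $m\in M$ put
\[
a(z)s^pm=\sum_{i\ge0}\binom pi s^{p-i}\bigl((-\operatorname{ad}s)^ia(z)\bigr)m .
\]
The sum is finite, and for $p\ge0$ it agrees with the given action. Apply any component of the Jacobi identity to $s^pm$ and multiply by $s^{-p}$. The result is an identity between polynomials in $p$ that holds for $p\ge0$, and hence for all $p$. The same argument shows that the action is well defined. The last claim follows from $[h_n,e[j]]=\alpha_0(h)e[j-n]$, because only finitely many monomials in the $e[j]$, $j<r$, are non-zero on a given vector.

(2) Since $e^p\neq0$ for all $p$ and $V$ is simple, $e[0]$ is injective on $V$. So $A$ is a module of order $0$ containing $V$.

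Let $M\neq0$ have order $r$, and put $s=e[r]$ and $u(z)=z^{-r}s^{-1}e(z)$. The binomial series in $u(z)-1$ defines fields $e(z)^p=z^{rp}s^pu(z)^p$ for all $p\in\ZZ$, and each coefficient of $u(z)^pm$ is polynomial in $p$. For $a$ of weight $n$, the relations
\[
(z-w)^n[e(z)^p,a(w)]=0,\qquad [e(z_0)^p,[\cdots[e(z_n)^p,a(w)]\cdots]]=0
\]
hold for $p\ge0$, because $e^p$ has weight $0$. They become polynomial in $p$ once the powers of $s$ and of the variables are removed, so they also hold for $p=-1$.

By the first relation, the fields of $V$ and $e(z)^{-1}$ are mutually local. They therefore generate a vertex algebra $A_M\supset V$ with module $M$ \cite{LiLoc}. By the second relation, the coefficients of negative powers of $z$ in $Y(e^{\pm1},z)$ are locally nilpotent on $A_M$. These two fields commute and have product $1$, so $e[0]$ is bijective on $A_M$. Thus $A_M$ has order $0$ and contains $V[e[0]^{-1}]$. This subspace contains the vacuum and is stable under the generating fields, so it is all of $A_M$. The action of the generating fields on it does not depend on $M$, so neither does the vertex algebra structure. The remaining claims hold because $e^{-1}$ must act by the series inverse to $e(z)$.
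\end{proof}

The weight $0$ space of $A$ is $\CC[Q]$. The fields $c_\alpha=e^{-\alpha}\partial e^\alpha$ are additive in $\alpha$, and we extend them linearly to $\alpha\in\h^*$. They commute with each other and satisfy $h(z)c_\alpha(w)\sim\alpha(h)(z-w)^{-2}$. Together with $\h$ they therefore generate a nondegenerate Heisenberg algebra of rank $2d$. Let $\Pi$ be its extension by the isotropic lattice $\{c_\alpha:\alpha\in Q\}$, called the half lattice algebra \cite{BDT}.

For $\ell\in Q^*$ and $\lambda\in\h^*/Q$, let $\Pi_{\ell,\lambda}$ be the sum over $\beta\in\lambda$ of the Fock spaces on which $h_0=\beta(h)$ and $(c_\alpha)_0=\alpha(\ell)$. This is a simple $\Pi$-module, on which
\begin{equation}\label{eq:vop}
e^\alpha(z)=\varepsilon^\alpha z^{\alpha(\ell)}\exp\Bigl(-\sum_{n\ne0}\frac{(c_\alpha)_n}{n}z^{-n}\Bigr),
\end{equation}
where $\varepsilon^\alpha$ shifts $\beta$ by $\alpha$. In particular, $e^\alpha[j]$ is locally nilpotent for $j<\alpha(\ell)$ and bijective for $j=\alpha(\ell)$.

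Put $\xi=k(\rho,\cdot)$, and give $\Pi$ the usual Heisenberg conformal vector plus $\partial c_\xi$. The central charge is then $2d$, and the charge $\beta$ subspace of $\Pi_{\ell,\lambda}$ has lowest weight
\begin{equation}\label{eq:lowest}
(\beta-\xi)(\ell)-\tfrac12k(\ell,\ell).
\end{equation}

\begin{thm}\label{thm:ffr}
There is a conformal isomorphism $A\cong\Pi\otimes W$, where $W$ is simple, $C_2$-cofinite and of CFT type. Let $M$ be a weak $A$-module on which the $h_0$ are semisimple and the $h_n$, $n>0$, are locally nilpotent. Then $M$ is a direct sum of modules $\Pi_{\ell,\lambda}\otimes N$, with $N$ a weak $W$-module.
\end{thm}

\begin{proof}
Let $m\in M$, and let $S$ be the commutative algebra generated by the modes of the $e^\alpha$, modulo the annihilator of $m$. Each $e^\alpha(z)$ is a unit of $S((z))$. After splitting $S$ into finitely many factors, such a unit is the product of a power of $z$, a unit of $S[[z]]$, and an element of $1+z^{-1}S[z^{-1}]$ with nilpotent non-constant coefficients. Taking logarithmic derivatives shows that $(c_\alpha)_0$ is semisimple with integer eigenvalues, and that $(c_\alpha)_n$ is locally nilpotent for $n>0$.

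Hence $M$ is a direct sum of Fock spaces. Integrating $\partial e^\alpha=c_\alpha e^\alpha$ gives \eqref{eq:vop}. So $M$ is a sum of modules $\Pi_{\ell,\lambda}$ tensored with multiplicity spaces.

For $M=A$ the weights are bounded below, so only $\ell=0$ occurs, by \eqref{eq:lowest}. Thus $A=\Pi\otimes W$, where $W$ is the commutant of the Heisenberg algebra. Since $L_1h=-2\xi(h)\mathbf 1$ and $L_1c_\alpha=0$, the difference between $\omega$ and the conformal vector of $\Pi$ lies in $W$. The algebra $W$ is of CFT type, because $A$ has non-negative weights and weight $0$ space $\CC[Q]$. Every non-zero ideal of $A$ meets $V$, so $A$ and $W$ are simple.

Finally, $R_A=\CC[Q]\otimes \operatorname{Sym}(\h)\otimes R_W$ is a quotient of $R_V[e^{-1}]$. By (G1), $R_W$ is finitely generated of Krull dimension $0$, and hence finite dimensional.
\end{proof}

\subsection{Examples}

The rank $d$ bosonic ghosts are of ghost type with $W=\CC$, and the class is closed under tensor products.

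Next let $V$ be the simple subregular W-algebra of $\mathfrak g=\mathfrak{sl}_n$ or $\mathfrak{so}_{2n+1}$ at a nondegenerate admissible level, with the Dynkin conformal vector. It is strongly generated by a current $J$, by neutral fields of integer weight, and by fields $G^\pm$ of charges $\pm1$ with $\Delta(G^+)=\Delta(G^-)$. Its associated variety is a Kleinian singularity of type A, on which $J$ is the moment map \cite{AraVar,AvE}. This gives (G1) and shows that $G^+$ is not nilpotent. So (G2) holds with $\rho=\Delta(G^+)J$ and $e=G^+$.

The inverse Hamiltonian reductions of \cite{Ada,AKR,Feh,FN} embed the universal subregular algebra into $\Pi$ tensored with the universal principal W-algebra of $\mathfrak g$. A comparison of characters shows that this embedding becomes an isomorphism when $G^+$ is inverted. So $W$ is the simple principal W-algebra, which is strongly rational \cite{AraVar,AraRat}. This family contains affine $\mathfrak{sl}_2$, the Bershadsky--Polyakov algebras and the $\mathcal B_p$ algebras \cite{ACGY}.

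\section{Standard modules}\label{sec:std}

In this section we fix the module category, classify its simple objects and expand them in standard modules.

\begin{defn}
Let $\cat$ be the category of finitely generated weak $V$-modules on which the $h_0$ are semisimple, the $h_n$, $n>0$, are locally nilpotent, and $L_0$ is locally finite.

A weak module is \emph{linearly bounded} if it is a direct sum of finite dimensional spaces of charge $\beta$ and generalised weight $w$, where $\beta$ runs through finitely many cosets of $Q$ and $\operatorname{Re}w\ge-C(1+|\beta|)$ for some constant $C$.
\end{defn}

\begin{prop}\label{prop:bound}
Every module in $\cat$ is linearly bounded.
\end{prop}

This is proved in Appendix \ref{sec:app}.

As $W$ is $C_2$-cofinite, it has finitely many simple weak modules $W_a$, and they are ordinary \cite{ABD}. We use the label $a=0$ for $W$ itself. The \emph{standard modules} are
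\[
E_x=\Pi_{\ell,\lambda}\otimes W_a,\qquad x=(\ell,\lambda,a).
\]
They are linearly bounded by \eqref{eq:lowest}, and $E_x$ has order $|x|=\alpha_0(\ell)$.

For any module $M$, let $M_{\ge r}$ be the submodule of vectors on which every $e[j]$ with $j<r$ acts nilpotently. The \emph{valuation} of $M$ is
\[
v(M)=\sup\{r:M=M_{\ge r}\}.
\]

\begin{thm}\label{thm:simples}\leavevmode
\begin{enumerate}
\item Linearly bounded modules have finite length. Hence they are precisely the objects of $\cat$.
\item Each $E_x$ has a unique simple $V$-submodule $L_x$, and $v(L_x)=|x|<v(E_x/L_x)$. The $L_x$ form a complete set of inequivalent simple objects of $\cat$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $L$ be simple and linearly bounded with constant $C$. Let $\alpha\in\Gamma$ and put $C_\alpha=C|\alpha|+2\rho(\alpha)$. We first show that some $e^\alpha[j]$ with $j\le C_\alpha$ is not locally nilpotent on $L$.

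Choose homogeneous vectors $m\in L^\beta$ and $m'\in L'$ with $\langle m',m\rangle=1$. For $n\ge1$, self-duality provides $f\in V^{-n\alpha}$ with $\Delta(f)=n\rho(\alpha)$, such that the operator product $f(z)e^{n\alpha}(w)$ has leading term $(z-w)^{-2n\rho(\alpha)}$. Then
\[
g(z,w)=(z-w)^{2n\rho(\alpha)}\langle m',f(z)e^{\alpha}(w)^nm\rangle=(z-w)^{2n\rho(\alpha)}\langle m',e^{\alpha}(w)^nf(z)m\rangle
\]
is a Laurent polynomial with $g(w,w)=1$. The second expression, together with the lower bound on the weights of $L^{\beta-n\alpha}$, shows that $g$ has degree at most $C_\alpha n+O(1)$ in $w$. If all $e^\alpha[j]$ with $j\le C_\alpha$ were nilpotent on $m$, the first expression would vanish at $w=0$ to order at least $(\lfloor C_\alpha\rfloor+1)n-O(1)$. This is impossible for large $n$.

Taking $\alpha=\alpha_0$, we see that $r=v(L)$ is finite, and $e[r]$ is injective on $L$ by simplicity. Every non-zero submodule of $L[e[r]^{-1}]$ meets $L$, so this localisation is a simple $A$-module. By Theorem \ref{thm:ffr} it is some $E_x$, with $x=(\ell,\lambda,a)$. For $\alpha\in\Gamma$, the previous paragraph gives $\alpha(\ell)\le C_\alpha$. Applying powers of the injective operator $e^\alpha[\alpha(\ell)]$ to $m$ gives $\alpha(\ell)\ge-C|\alpha|$. So $\ell$ lies in a finite set that depends only on $C$.

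Now let $N\neq0$ be any $V$-submodule of a standard module $E_x$, and let $r=|x|$. Then $N[e[r]^{-1}]$ is an $A$-submodule, so it equals $E_x$. Thus $e[r]$ is locally nilpotent on $E_x/N$, and any two non-zero submodules intersect. In particular, $E_x$ has at most one simple submodule.

It follows that a linearly bounded module has only finitely many isomorphism classes of simple subquotients. Each has finite multiplicity, because the homogeneous spaces are finite dimensional. This proves (1), and so $E_x$ does have a simple submodule $L_x$. The $L_x$ are inequivalent because the $A$-module $E_x$ is recovered from $L_x$ by localisation.
\end{proof}

For the rank $1$ ghosts, the modules in $\cat$ with real charges form the category $\mathscr F$ of \cite{AW}.

Let $K$ be the free abelian group on symbols $[x]$. Let $\widehat K$ consist of the formal sums that have finitely many terms with $|x|<r$, for each $r$. By Theorem \ref{thm:simples}, the classes of the $E_x$ and of the $L_x$ are related unitriangularly, so the following makes sense.

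\begin{defn}
The \emph{standard expansion} of $M\in\cat$ is the unique element $\chi(M)=\sum_x\chi_x(M)[x]$ of $\widehat K$ such that, for every $r$, the class
\[
[M]-\sum_{|x|<r}\chi_x(M)[E_x]
\]
in the Grothendieck group is a combination of simple modules of valuation at least $r$.
\end{defn}

The map $\chi$ is additive and is injective on the Grothendieck group. It satisfies $\chi(E_x)=[x]$, and $\chi(M)$ involves only orders $|x|\ge v(M)$.

\begin{rmk}
Suppose that $M$ has a left or right resolution by standard modules whose orders tend to $+\infty$. The valuations of the syzygies then also tend to $+\infty$, so the Euler characteristic of the resolution is $\chi(M)$. Thus $\chi$ is the expansion used in the standard module formalism.
\end{rmk}

\begin{prop}\label{prop:typical}
If $W$ is rational, then for $\lambda$ outside countably many hypersurfaces, all $E_{\ell,\lambda,a}$ are simple and all modules in $\cat$ with charges in $\lambda$ are semisimple. Conversely, if all modules with charges in some $\lambda$ are semisimple, then $W$ is rational.
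\end{prop}

\begin{proof}
Fix $\ell$ and $a$. The charge spaces $E^\beta$ of the modules $E_{\ell,\lambda,a}$, for $\beta\in\h^*$, can all be identified with one vector space, graded by the level above the lowest weight. The modes of $V^0$ act on it polynomially in $\beta$. Consider the condition that these modes generate all linear maps between any two levels up to $n$. This condition is Zariski open in $\beta$.

It is also non-empty. Indeed, $e[|x|]\colon E^\beta\to E^{\beta+\alpha_0}$ is a level preserving bijection, and it is locally nilpotent on $E_x/L_x$. So for large $p$, the irreducible $V^0$-module $L_x^{\beta+p\alpha_0}$ contains all levels up to $n$, and the density theorem applies.

Outside countably many hypersurfaces, all charge spaces of $E_x$ are therefore irreducible. As $V$ is simple, $Y(b,z)m\ne0$ for all non-zero $b\in V$ and $m\in E_x$ \cite{DL}. So $L_x$ meets every charge space, and $L_x=E_x$.

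By \eqref{eq:lowest}, we may also assume that standard modules with different $\ell$ have incongruent weights modulo $\ZZ$. Any module with charges in $\lambda$ is then a direct sum of modules that have an order. These are $A$-modules, and so they are semisimple if $W$ is rational.

Conversely, let $N$ be a finite length $W$-module. Any $V$-linear projection of $\Pi_{0,\lambda}\otimes N$ is $A$-linear by Lemma \ref{lem:loc}. So $N$ is semisimple if $\Pi_{0,\lambda}\otimes N$ is semisimple over $V$.
\end{proof}

\section{Exact fusion}\label{sec:tensor}

In this section and the next we assume that $W$ is self-dual. This holds, for example, if $W$ has no weight $1$ fields. The fusion product $M\fuse N$ is the object of $\cat$, if there is one, that represents logarithmic intertwining operators out of $M$ and $N$.

\begin{thm}\label{thm:exact}
Fusion products exist in $\cat$, and $\fuse$ is exact in each variable.
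\end{thm}

The proof occupies the rest of this section.

\subsection{An auxiliary vertex operator algebra}

Choose a positive definite form $(\,,)\colon Q\times Q\to2\ZZ$. Let $\bigoplus_{\alpha\in Q}\mathcal F_\alpha$ be the corresponding lattice vertex operator algebra, with currents $\mathfrak l$ and highest weight vectors $|\alpha\rangle$. For $M\in\cat$ with charges in $\beta_0+Q$, put
\[
\widehat M=\bigoplus_{\alpha\in Q}M^{\beta_0+\alpha}\otimes\mathcal F_\alpha .
\]
We call $\beta_0$ the base point. With base point $0$, the spaces $\widehat V\subset\widehat A$ are vertex operator algebras of CFT type. Each $\widehat M$ is a grading restricted generalised $\widehat V$-module, because the quadratic weights of the $\mathcal F_\alpha$ dominate the linear bound.

Let $\widehat\cat$ be the category of finitely generated, grading restricted generalised $\widehat V$-modules on which the zero modes of $\h$ and $\mathfrak l$ are semisimple, the latter with eigenvalues in $Q$.

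\begin{lem}\label{lem:flip}
The objects of $\widehat\cat$ are the finite direct sums of modules $\widehat M$. The assignment $M\mapsto\widehat M$ is bijective on submodules, on homomorphisms when the base points agree, and on intertwining operators when the base points add. The same holds for modules over $A$ and $\widehat A$.
\end{lem}

\begin{proof}
The difference between the $\h$-charge and the $\mathfrak l$-charge commutes with $\widehat V$, so we may assume that it takes a single value $\beta_0$. Decomposing into Fock spaces for $\mathfrak l$ then gives the required form as a vector space.

The commutation relations with $\mathfrak l$ force any module action or intertwining operator to factor uniquely as $\mathcal Y\otimes Y$, where $Y$ is the lattice vertex operator. Take matrix elements between lattice highest weight vectors. The commutativity and associativity relations for $\mathcal Y\otimes Y$ then become those for $\mathcal Y$, multiplied by $(z-w)^{(\alpha,\alpha')}z^{(\alpha,\alpha'')}w^{(\alpha',\alpha'')}$. This factor is a non-zero rational function, so the two Jacobi identities are equivalent. Submodules and homomorphisms factor in the same way.
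\end{proof}

\begin{prop}\label{prop:c1}
Every module in $\widehat\cat$ is $C_1$-cofinite.
\end{prop}

This is also proved in Appendix \ref{sec:app}. We use the following results from the literature.
\begin{itemize}
\item[(T1)] The $C_1$-cofinite grading restricted generalised modules of any vertex operator algebra form a vertex tensor category, and hence a braided one \cite{HLZ,HuaC1}. The product represents intertwining operators and is spanned by the coefficients of the universal one.
\item[(T2)] A conformal extension $A$ lying in an abelian vertex tensor category is a commutative algebra in it. Its local modules, under $\otimes_A$, are the vertex algebra $A$-modules lying in the category, under fusion \cite{HKL,CKM}.
\item[(T3)] If such a category is closed under contragredients, then it is a Grothendieck--Verdier category whose dualising object is the contragredient of the unit \cite{ALSW}. So is the category of all right $A$-modules in it, with dualising object $A'$ \cite[Section 3]{CMSY}.
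\item[(T4)] The module category of a simple, self-dual, $C_2$-cofinite vertex operator algebra of CFT type is rigid. This is \cite{HuaRig} in the rational case and \cite[Theorem 4.5]{McR} in general.
\end{itemize}

Zero modes of currents act as derivations on intertwining operators, and $C_1$-cofinite modules are finitely generated. So $\widehat\cat$ is a tensor subcategory of the category in (T1). It is abelian and closed under contragredients, since its objects have finite length. Lemma \ref{lem:flip} now shows that fusion products exist in $\cat$, with $\widehat{M\fuse N}=\widehat M\fuse\widehat N$.

From here on we work in $\widehat\cat$ and omit the hats. We apply $v$ and $\chi$ to the underlying $V$-modules.

The unit $V$ is self-dual before its conformal vector is shifted by $\partial\rho$, and this shift twists contragredients by spectral flow along $2\rho$. So $V'$ is a spectral flow of $V$. It is therefore invertible, by the compatibility of spectral flow with fusion \cite[Proposition 2.4]{LiFlow}.

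\subsection{Modules over the free field algebra}

\begin{lem}\label{lem:val}
We have $v(M\fuse N)\ge v(M)+v(N)$.
\end{lem}

\begin{proof}
We argue with the underlying $V$-modules. Let $\mathcal Y$ be the universal intertwining operator. Let $m_1\in M$ and $m_2\in N$ be homogeneous, and let $m_3$ be a coefficient of $\mathcal Y(m_1,x)m_2$. Suppose that $j$ is minimal such that $e[j]$ is not nilpotent on $m_3$. We must show that $j\ge v(M)+v(N)$.

For every $n$, the coefficient of $z^{jn}$ in $e(z)^nm_3$ is non-zero. Indeed, the operator producing it is $e[j]^n$ plus commuting operators that are nilpotent on $m_3$. Choose a homogeneous functional $m'$ that does not vanish on this coefficient.

By the Jacobi identity for the vector $e^n$, the series $\langle m',e(z)^n\mathcal Y(m_1,x)m_2\rangle$ is the expansion at $\infty$ of a non-zero rational function of $z$, regular away from $0$, $x$ and $\infty$. Its expansions at $x$ and at $0$ are
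\[
\langle m',\mathcal Y(e(z-x)^nm_1,x)m_2\rangle\quad\text{and}\quad\langle m',\mathcal Y(m_1,x)e(z)^nm_2\rangle .
\]
These vanish to orders at least $v(M)n-O(1)$ and $v(N)n-O(1)$, respectively. The weights in the charge space of $m_3$ are bounded below, so the degree at $\infty$ is at most $jn+O(1)$. The degree is at least the sum of the two orders. Dividing by $n$ and letting $n\to\infty$ completes the proof.
\end{proof}

Let $\cat_A$ be the category of all right $A$-modules in $\cat$, local or not. We make $K$ and $\widehat K$ into commutative rings by
\[
[\ell,\lambda,a]\,[\ell',\lambda',b]=\sum_{a'}[W_a\fuse W_b:W_{a'}]\;[\ell+\ell',\lambda+\lambda',a'].
\]

\begin{prop}\label{prop:CA}
The simple objects of $\cat_A$ are the standard modules. The category $\cat_A$ is rigid, and $\chi(X\otimes_AY)=\chi(X)\chi(Y)$ for $X,Y\in\cat_A$.
\end{prop}

\begin{proof}
We have $v(A)=0$ and $v(A/V)\ge1$. Let $X\in\cat_A$ have action $\mu$. By Lemma \ref{lem:val}, each $X_{\ge r}$ is an $A$-submodule.

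Let $\mathcal M$ be the double braiding on $X_{\ge r}\fuse A$. The map $\mu\circ(\mathcal M-\id)$ vanishes on $X_{\ge r}\fuse V$, so it factors through $X_{\ge r}\fuse(A/V)$. By Lemma \ref{lem:val} again, its image lies in $X_{\ge r+1}$. Thus $X_{\ge r}/X_{\ge r+1}$ is local. The filtration is finite by Theorem \ref{thm:simples}, so simple objects are local. They are standard by (T2) and Theorem \ref{thm:ffr}.

The algebra $\widehat A$ is $\widehat\Pi\otimes W$, where $\widehat\Pi$ is a lattice algebra tensored with a Heisenberg algebra. The modules $\widehat\Pi_{\ell,\lambda}$ are simple currents with additive labels, and fusion over $\widehat\Pi\otimes W$ is computed factor by factor \cite{CKMglue}. So standard modules multiply as in $K$, and by (T4) they are rigid in $\cat_A$. Moreover, $A'$ is invertible in $\cat_A$, since $W'\cong W$.

We extend rigidity to all objects as in \cite{CMSY}. By (T3), $\cat_A$ has internal homs $[P,Y]$, and $[P,A]$ is exact in $P$ because $A'$ is invertible. The canonical map $Y\otimes_A[P,A]\to[P,Y]$ goes from a right exact functor of $P$ to a left exact one. It is an isomorphism for simple $P$, and hence for all $P$ by induction on length. The same argument applies on the other side, so $\cat_A$ is rigid. In particular $\otimes_A$ is exact, which gives the last claim.
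\end{proof}

\subsection{Exactness of induction}

Let $F\colon\cat\to\cat_A$ be the monoidal functor $F(X)=X\fuse A$. It is left adjoint to restriction, and $F(X)\otimes_AY\cong X\fuse Y$ for $Y\in\cat_A$.

\begin{prop}\label{prop:F}
The functor $F$ is exact and faithful.
\end{prop}

\begin{proof}
Let $\iota\colon V\to A$ be the inclusion, and put $B=A'\fuse(V')^{-1}$. The pairing $A\fuse A'\to V'$ gives a map $\ev\colon A\fuse B\to V$. The composite $\ev\circ(\iota\fuse\id)$ is surjective, because $A'\to V'$ is. By rigidity of $\cat_A$, the map $F(\ev)$ corresponds to a map $\phi\colon F(A)\to F(B)^*$. Let $I=\ker\phi$.

We claim that the multiplication $\mu\colon F(A)\to A$ vanishes on $I$. If not, then $\mu(I)=A$, since $A$ is simple in $\cat_A$. So $F(A)/I$ is a quotient of $\ker\mu$. As $F(\iota)$ splits $\mu$, we have $\ker\mu\cong(A/V)\fuse A$, which has positive valuation by Lemma \ref{lem:val}. The simple object $A$ has valuation $0$, so the composite $A\to F(A)\to F(A)/I$ is zero. This says that $F(\ev\circ(\iota\fuse\id))=0$. But $F$ is right exact, so this map is onto $A$, a contradiction.

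Now let $i\colon Y\to Z$ be injective in $\cat$, and let $g\colon X\to Y\fuse A$ be the kernel of $i\fuse\id_A$. The map
\[
(\id_Y\fuse\ev)\circ(g\fuse\id_B)\colon X\fuse B\to Y
\]
becomes zero after composing with $i$, so it is zero. Applying $F$ gives $(\id\otimes\phi)\circ F(g)=0$. Since $\otimes_A$ is exact, $F(g)$ has image in $F(Y)\otimes_AI$. By the claim, $(\id\otimes\mu)\circ F(g)=0$. The restriction of this map to $X\fuse V$ is $g$, so $g=0$. Hence $F$ is exact.

Finally, $F(L_x)\neq0$ by adjunction, because $L_x$ embeds in $E_x$. So $F$ is faithful.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Existence was shown above. We have $F(M\fuse N)\cong F(M)\otimes_AF(N)$, which is exact in $M$ and $N$. An exact faithful functor reflects exactness.
\end{proof}

\section{The Verlinde formula}\label{sec:ver}

In this section we determine the class of every fusion product and then express the answer in terms of modular data.

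\subsection{Fusion product formulae}

\begin{thm}\label{thm:ring}
For all $M,N\in\cat$,
\begin{equation}\label{eq:ring}
\chi(M\fuse N)\,\chi(V)=\chi(M)\,\chi(N).
\end{equation}
The element $\chi(V)$ is invertible. Its inverse $D$, and each product $D\chi(M)$, is a finite sum with non-negative integer coefficients. The module $M\fuse E_x$ has a finite filtration by standard modules, with multiplicities $D\chi(M)[x]$.
\end{thm}

\begin{proof}
Put $\Phi(M)=\chi(F(M))$ and $D=\Phi(A)$. By Propositions \ref{prop:CA} and \ref{prop:F}, $\Phi$ is additive and multiplicative, and its values are finite sums with non-negative coefficients. The isomorphisms $E_x\fuse A\cong A\fuse E_x\cong F(A)\otimes_AE_x$ of $V$-modules give $\Phi(E_x)=D[x]$.

By Lemma \ref{lem:val}, $\Phi(L_x)$ involves only orders at least $|x|$. Applying $\Phi$ to the definition of $\chi(M)$ and letting $r\to\infty$, we obtain
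\[
\Phi(M)=D\chi(M).
\]
Taking $M=V$ gives $D\chi(V)=1$, and multiplicativity of $\Phi$ then gives \eqref{eq:ring}. For the last claim, take a composition series of $M\fuse E_x\cong F(M)\otimes_AE_x$ in $\cat_A$.
\end{proof}

Since $\chi$ is injective on the Grothendieck group, \eqref{eq:ring} determines the composition factors of every fusion product. When $W$ is rational and the total charge is typical in the sense of Proposition \ref{prop:typical}, it determines the product up to isomorphism.

\begin{rmk}
For the rank $1$ ghosts, in the notation of \cite{AW}, we have $A=\mathcal W_0^+$ and $A/V=\sigma^{-1}V$. So $\chi(V)=(1+\sigma^{-1})^{-1}$, and $\mathcal W_\lambda\fuse\mathcal W_\mu$ has class $(1+\sigma^{-1})[\mathcal W_{\lambda+\mu}]$. This is the fusion rule found there.
\end{rmk}

\subsection{Modular data}

Assume now that $W$ is strongly rational, and let $S^W$ be its modular $S$-matrix \cite{Zhu}. By Huang's theorem \cite{HuaVer}, $S^W_{0b}\neq0$ and the maps $a\mapsto S^W_{ab}/S^W_{0b}$ are characters of the fusion ring of $W$.

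We restrict to charges in $Q\otimes\mathbb R$. For $y=(\ell',\lambda',b)$, the symbol $\int dy$ denotes summation over $\ell'$ and $b$, combined with normalised Haar integration over $\lambda'\in(Q\otimes\mathbb R)/Q$.

Let $u\in\h$ and $q=e^{2\pi i\tau}$. By \eqref{eq:lowest} and Poisson summation, the character of $E_x$ is the sum of point masses
\[
\operatorname{ch}_x(u,\tau)=\operatorname{tr}_{E_x}e^{2\pi i(u_0-\xi(u))}q^{L_0-c/24}
=\frac{q^{-k(\ell,\ell)/2}\operatorname{ch}_{W_a}(\tau)}{\eta(\tau)^{2d}}\sum_{m\in Q^*}e^{2\pi i(\lambda-\xi)(m)}\delta(u+\ell\tau-m).
\]
We transform point masses by $\delta(u/\tau)=\tau^d\delta(u)$. Other conventions change only an overall phase, which cancels below. Substituting $(u/\tau,-1/\tau)$ and setting $\ell'=-m$ gives
\[
e^{-\pi ik(u,u)/\tau}\operatorname{ch}_x(u/\tau,-1/\tau)=\int S_{x,y}\operatorname{ch}_y(u,\tau)\,dy,
\]
where
\begin{equation}\label{eq:S}
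S_{x,y}=i^d\,e^{2\pi i\left(k(\ell,\ell')-(\lambda-\xi)(\ell')-(\lambda'-\xi)(\ell)\right)}S^W_{ab}.
\end{equation}
The inverse kernel $S^{-1}_{y,x}$ is obtained by inverting the scalar prefactor and the matrix $S^W$.

Following the formalism, we define
\[
S_M(y)=\sum_x\chi_x(M)S_{x,y}.
\]
For fixed $\ell'$ and $b$, this is a formal series in the $e^{-2\pi i\lambda'(\ell)}$ with finitely many terms below each order. Such series can be multiplied, and they are integrated term by term.

\begin{thm}[Standard Verlinde formula]
Let $V$ be of ghost type with $W$ strongly rational, and let $M,N\in\cat$ have real charges. Then
\begin{equation}\label{eq:verlinde}
\chi(M\fuse N)=\int\mathsf N_{M,N}^{\,x}\,[x]\,dx,\qquad
\mathsf N_{M,N}^{\,x}=\int\frac{S_M(y)\,S_N(y)\,S^{-1}_{y,x}}{S_V(y)}\,dy .
\end{equation}
Moreover, $1/S_V$ and $S_M/S_V$ are trigonometric polynomials in $\lambda'$.
\end{thm}

\begin{proof}
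Let $o$ be the label of the standard module $A$, and put $\pi_y([x])=S_{x,y}/S_{o,y}$. By \eqref{eq:S}, this is $S^W_{ab}/S^W_{0b}$ times an exponential whose exponent is additive in $(\ell,\lambda)$. So $\pi_y$ is a ring homomorphism from $\widehat K$ to formal series, and $S_M(y)=S_{o,y}\,\pi_y(\chi(M))$.

Theorem \ref{thm:ring} now shows that $1/S_V=\pi_y(D)/S_{o,y}$ and $S_M/S_V=\pi_y(D\chi(M))$ are trigonometric polynomials, and that
\[
S_MS_N/S_V=S_{M\fuse N}.
\]
It remains to invert the kernel. In $\int S_{x',y}S^{-1}_{y,x}\,dy$, integration over $\lambda'$ equates the $Q^*$ labels of $x$ and $x'$, and summation over $b$ equates their $W$-module labels. Summation over $\ell'$ then gives the delta distribution in their charges. This proves \eqref{eq:verlinde}.
\end{proof}

\begin{rmk}
Resolutions whose orders tend to $-\infty$ are also used in practice. Applying the exact functor $F$ to such a resolution shows that its Euler characteristic $\chi'$ satisfies $D\chi'=\Phi(M)$. It therefore gives another expansion of the same rational function $S_M$.
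\end{rmk}

\appendix

\section{Finiteness estimates -- Proofs of Propositions \ref{prop:bound} and \ref{prop:c1}}\label{sec:app}

In this appendix we extract two estimates from (G1).

Choose homogeneous strong generators $a^i$ of $V$, with $\Delta(a^i)>0$ and charges $\alpha_i$, that include a basis of $\h$. Let $M\in\cat$. Choose a finite dimensional generating subspace $N$ that is spanned by homogeneous vectors and is stable under the $h_n$, $n\ge0$. Filter $M$ by letting $G_pM$ be spanned by the vectors $b^1[j_1]\cdots b^s[j_s]n$, with $n\in N$, $b^t\in V$ and $\sum_t\Delta(b^t)\le p$.

Commutators lower the total $\Delta$, so the symbols of modes commute on $\gr M$. The formulae for normally ordered products and derivatives show that the symbol of $b(z)$ depends only on the class of $b$ in $R_V$, and is multiplicative in $b$.

Let $x_{i,j}$ be the symbol of $a^i[j]$, and let $\mathcal O\subset\operatorname{End}(\gr M)$ be the algebra generated by these symbols. Then $\gr M=\mathcal ON$. There is a constant $C_0$ such that $x_{i,j}=0$ for $j<-C_0$, and the symbols of the currents $h(z)$ have no poles. Every prime ideal of $\mathcal O$, with residue field $\kappa$, thus gives a homomorphism
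\[
\gamma\colon R_V\to\kappa((z)),\qquad a^i\mapsto\sum_jx_{i,j}z^j,\qquad \gamma(\h)\subset\kappa[[z]].
\]

\begin{proof}[Proof of Proposition \ref{prop:bound}]
By (G1) and the graded Nakayama lemma, $R_V^0$ is finite over $\operatorname{Sym}(\h)$. So $\gamma(R_V^0)\subset\kappa[[z]]$. If a neutral monomial $\prod_tx_{i_t,j_t}$ is non-zero in $\kappa$, then $\gamma(\prod_ta^{i_t})$ is non-zero and has order at most $\sum_tj_t$. Therefore every neutral monomial with $\sum_tj_t<0$ is nilpotent.

By Gordan's lemma, minimal neutral multisets of the $\alpha_i$ have size at most some $s_0$. Split a non-zero monomial of charge $\beta$ into minimal neutral blocks and a remainder that has no neutral factor. The charges occurring at least $s_0$ times in the remainder satisfy no non-trivial relation with non-negative coefficients, so they lie in an open half space. Hence the remainder has $O(1+|\beta|)$ factors.

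There are only finitely many possible blocks with $\sum_tj_t<0$, and they are all nilpotent. So the monomial contains boundedly many of them. Every other block raises weight by $\sum_t(j_t+\Delta(a^{i_t}))\ge\frac12$.

The weight of the monomial is thus at least half its number of blocks, minus $O(1+|\beta|)$. This gives the linear bound. It also bounds the number of factors in terms of the charge and weight, so there are only finitely many non-zero monomials of each charge and weight.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:c1}]
The images of the negative modes of $\mathfrak l$ lie in $C_1(\widehat M)$. Modulo these images, $\widehat M$ is identified with $M$. Under this identification, $Y(a^i\otimes|\alpha_i\rangle,z)(m\otimes|\beta\rangle)$ becomes $z^{(\alpha_i,\beta)}a^i(z)m$. The coefficients of non-negative powers of $z$ in this expression also lie in $C_1(\widehat M)$.

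It therefore suffices to show that $\bigoplus_{\beta\in Q}T^\beta$ is finite dimensional, where $T^\beta$ is the quotient of $(\gr M)^{\beta_0+\beta}$ by the images of all $x_{i,j}$ with
\begin{equation}\label{eq:kill}
j\ge-(\alpha_i,\beta-\alpha_i).
\end{equation}

By Carath\'eodory's theorem, the charge $\beta'$ of a monomial is a non-negative combination of linearly independent charges $\alpha_i$ occurring in it. If $\beta'\neq0$, one of these charges satisfies $(\alpha_i,\beta')\ge\epsilon|\beta'|$, for a fixed $\epsilon>0$. Since $j\ge-C_0$, it follows that for $|\beta|$ large, every monomial contributing to $T^\beta$ has a factor satisfying \eqref{eq:kill}. So $T^\beta=0$ for all but finitely many $\beta$.

Now fix $\beta$ and choose $j_0$ large. Let $\mathcal J\subset\mathcal O$ be the ideal generated by the symbols of all modes of $\h$ and by the $x_{i,j}$ with $j\ge j_0$. Then $T^\beta$ is a quotient of a charge space of $\gr M/\mathcal J\gr M$, and $\mathcal O/\mathcal J$ is finitely generated.

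At every prime containing $\mathcal J$ we have $\gamma(\h)=0$. By (G1), $\gamma$ then kills every element of $R_V^0$ of positive degree. So all non-constant neutral monomials are nilpotent in $\mathcal O/\mathcal J$. By Gordan's lemma, the neutral subalgebra of $\mathcal O/\mathcal J$ is generated by finitely many such monomials, and each charge space is a finite module over it. Hence these charge spaces are finite dimensional, and so is $T^\beta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{HuaVer} Y-Z Huang. Vertex operator algebras and the Verlinde conjecture. \emph{Commun. Contemp. Math.}, 10:103--154, 2008.

\bibitem{CR} T Creutzig and D Ridout. Modular data and Verlinde formulae for fractional level WZW models I, II. \emph{Nucl. Phys.}, B865:83--114, 2012; B875:423--458, 2013.

\bibitem{RW} D Ridout and S Wood. The Verlinde formula in logarithmic CFT. \emph{J. Phys. Conf. Ser.}, 597, 2015.

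\bibitem{AW} R Allen and S Wood. Bosonic ghostbusting: the bosonic ghost vertex algebra admits a logarithmic module category with rigid fusion. \emph{Comm. Math. Phys.}, 390, 2022.

\bibitem{CreTen} T Creutzig. Tensor categories of weight modules of $\widehat{\mathfrak{sl}}_2$ at admissible level. \emph{J. Lond. Math. Soc.}, 110, 2024.

\bibitem{CMY} T Creutzig, R McRae and J Yang. Ribbon categories of weight modules for affine $\mathfrak{sl}_2$ at admissible levels. arXiv:2411.11386.

\bibitem{NORW} H Nakano, F Orosz Hunziker, A Ros Camacho and S Wood. Fusion rules and rigidity for weight modules over the simple admissible affine $\mathfrak{sl}(2)$ and $N=2$ superconformal vertex operator superalgebras. Preprint, 2024.

\bibitem{CL} T Creutzig and S Lentner. Affine $\mathfrak{sl}_2$ at admissible levels and quantum $\mathfrak{sl}_{2|1}$. arXiv:2609.12895.

\bibitem{CreVer} T Creutzig. Resolving Verlinde's formula of logarithmic CFT. arXiv:2411.11383.

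\bibitem{McR} R McRae. Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras. arXiv:2611.17732.

\bibitem{AvEL} T Arakawa, J van Ekeren and H Li. Modular invariance of characters of quasi-lisse vertex algebras. arXiv:2605.29921.

\bibitem{FR} Z Fehily and D Ridout. Modularity of Bershadsky--Polyakov minimal models. \emph{Lett. Math. Phys.}, 112, 2022.

\bibitem{CLR} T Creutzig, S Lentner and M Rupert. An algebraic theory for logarithmic Kazhdan--Lusztig correspondences. arXiv:2306.11492.

\bibitem{LiForm} H Li. Symmetric invariant bilinear forms on vertex operator algebras. \emph{J. Pure Appl. Algebra}, 96, 1994.

\bibitem{MSV} F Malikov, V Schechtman and A Vaintrob. Chiral de Rham complex. \emph{Comm. Math. Phys.}, 204:439--473, 1999.

\bibitem{Mat} O Mathieu. Classification of irreducible weight modules. \emph{Ann. Inst. Fourier}, 50, 2000.

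\bibitem{LiLoc} H Li. Local systems of vertex operators, vertex superalgebras and modules. \emph{J. Pure Appl. Algebra}, 109, 1996.

\bibitem{BDT} S Berman, C Dong and S Tan. Representations of a class of lattice type vertex algebras. \emph{J. Pure Appl. Algebra}, 176, 2002.

\bibitem{AraVar} T Arakawa. Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of W-algebras. \emph{Int. Math. Res. Not.}, 2015.

\bibitem{AvE} T Arakawa and J van Ekeren. Rationality and fusion rules of exceptional W-algebras. \emph{J. Eur. Math. Soc.}, 25, 2023.

\bibitem{Ada} D Adamovi\'c. Realizations of simple affine vertex algebras and their modules: the cases $\widehat{sl(2)}$ and $\widehat{osp(1,2)}$. \emph{Comm. Math. Phys.}, 366, 2019.

\bibitem{AKR} D Adamovi\'c, K Kawasetsu and D Ridout. A realisation of the Bershadsky--Polyakov algebras and their relaxed modules. \emph{Lett. Math. Phys.}, 111, 2021.

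\bibitem{Feh} Z Fehily. Subregular W-algebras of type A. \emph{Commun. Contemp. Math.}, 25, 2023.

\bibitem{FN} J Fasquel and S Nakatsuka. Orthosymplectic Feigin--Semikhatov duality. arXiv:2307.14574.

\bibitem{AraRat} T Arakawa. Rationality of W-algebras: principal nilpotent cases. \emph{Ann. of Math.}, 182, 2015.

\bibitem{ACGY} D Adamovi\'c, T Creutzig, N Genra and J Yang. The vertex algebras $\mathcal R^{(p)}$ and $\mathcal V^{(p)}$. \emph{Comm. Math. Phys.}, 383, 2021.

\bibitem{ABD} T Abe, G Buhl and C Dong. Rationality, regularity, and $C_2$-cofiniteness. \emph{Trans. Amer. Math. Soc.}, 356, 2004.

\bibitem{DL} C Dong and J Lepowsky. \emph{Generalized Vertex Algebras and Relative Vertex Operators}. Birkh\"auser, 1993.

\bibitem{HLZ} Y-Z Huang, J Lepowsky and L Zhang. Logarithmic tensor category theory I--VIII. arXiv:1012.4193 and subsequent parts.

\bibitem{HuaC1} Y-Z Huang. $C_1$-cofiniteness and vertex algebraic tensor categories. arXiv:2509.10737.

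\bibitem{HKL} Y-Z Huang, A Kirillov and J Lepowsky. Braided tensor categories and extensions of vertex operator algebras. \emph{Comm. Math. Phys.}, 337, 2015.

\bibitem{CKM} T Creutzig, S Kanade and R McRae. Tensor categories for vertex operator superalgebra extensions. \emph{Mem. Amer. Math. Soc.}, 295, 2024.

\bibitem{ALSW} R Allen, S Lentner, C Schweigert and S Wood. Duality structures for module categories of vertex operator algebras and the Feigin Fuchs boson. arXiv:2107.05718.

\bibitem{CMSY} T Creutzig, R McRae, K Shimizu and H Yadav. Commutative algebras in Grothendieck--Verdier categories, rigidity, and vertex operator algebras. arXiv:2409.14618.

\bibitem{HuaRig} Y-Z Huang. Rigidity and modularity of vertex tensor categories. \emph{Commun. Contemp. Math.}, 10:871--911, 2008.

\bibitem{LiFlow} H Li. The physics superselection principle in vertex operator algebra theory. \emph{J. Algebra}, 196:436--457, 1997.

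\bibitem{CKMglue} T Creutzig, S Kanade and R McRae. Gluing vertex algebras. \emph{Adv. Math.}, 396, 2022.

\bibitem{Zhu} Y Zhu. Modular invariance of characters of vertex operator algebras. \emph{J. Amer. Math. Soc.}, 9, 1996.

\end{thebibliography}

\end{document}
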